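\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}}

\title{The inducibility of long cycles and paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the 1975 paper that introduced inducibility, Pippenger and Golumbic conjectured that the cycle $C_k$ has inducibility $k!/(k^k-k)$ for every $k\ge5$. We prove this for all sufficiently large $k$. We also determine the inducibility of all sufficiently long paths, showing that Exoo's construction from 1986 is optimal. For both problems we give an exact recursive description of the extremal graphs on $n\ge k^2$ vertices. For large $k$, the proof also settles a conjecture of Grzesik and Kielak on triangle-free graphs and gives the inducibilities of directed paths conjectured by Choi, Lidick\'y and Pfender. The main tool is an entropy stability theorem for induced paths whose constants do not depend on the length of the path.
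\end{abstract}

\section{Introduction}

Let $H$ be a graph on $h$ vertices. Write $I(H,G)$ for the number of vertex subsets of $G$ that induce $H$, and $I(H,n)$ for its maximum over $n$-vertex graphs $G$. Graphs attaining the maximum are \emph{extremal}. The \emph{inducibility} of $H$ is
\[
i(H)=\lim_{n\to\infty} I(H,n)\Big/\binom nh .
\]
We write $P_h$ for the path on $h$ vertices.

A \emph{blow-up} of $C_k$ is a graph with a partition into parts $V_j$, $j\in\mathbb Z_k$, such that vertices in different parts are adjacent exactly when the parts are consecutive. The graphs inside the parts are arbitrary. The blow-up is \emph{balanced} if the part sizes differ by at most one. The \emph{iterated blow-up} on $k^s$ vertices is the balanced blow-up in which each part induces the iterated blow-up on $k^{s-1}$ vertices.

\subsection{Previous results}

\paragraph{Cycles.}
Iterated blow-ups give $i(C_k)\ge k!/(k^k-k)$. Pippenger and Golumbic \cite{PG} conjectured that equality holds for $k\ge5$, and proved this up to a factor $2e$. Hefetz and Tyomkyn \cite{HT} reduced the factor to $128e/81$. The best general bound known to us is
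\[
I(C_k,n)\le 2(n/k)^k,
\]
due to Kr\'al', Norin and Volec \cite{KNV}. Balogh, Hu, Lidick\'y and Pfender \cite{BHLP} proved the conjecture for $k=5$ using flag algebras; see also \cite{LMP}.

\paragraph{Paths.}
The best general bounds known to us are
\[
\frac{h!}{(h+1)^{h-1}-1}\le i(P_h)\le\frac{h!}{2(h-1)^{h-1}},
\]
whose ratio tends to $e^2/2$. The lower bound is due to Exoo \cite{Exoo} and comes from iterated blow-ups of $C_{h+1}$. The upper bound was noted by Even-Zohar and Linial \cite{EL}. The lower bound is not tight for $h=4,5$ \cite{Exoo,EL}.

\paragraph{Restricted and oriented hosts.}
Yuster \cite{Y25} recently began a systematic study of the inducibility $i_r(H)$ in $K_r$-free graphs, with exact results for many Tur\'an graphs $H$; see also \cite{LMZ}. For cycles, Grzesik and Kielak \cite{GK} conjectured that a triangle-free graph has at most $(n/k)^k$ induced $k$-cycles when $k\ge5$. The case $k=5$ is Erd\H{o}s's pentagon problem, solved in \cite{Grz,HHKNR}. Choi, Lidick\'y and Pfender \cite{CLP} conjectured values for the inducibility of the directed path $\vec P_h$, both among all oriented graphs and among those with no transitive triangle. They proved the second for $h=4$.

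\subsection{New results}

There is an absolute constant $k_0$ for which the following statements hold.

\begin{theorem}\label{t:main}
For all $k\ge k_0$ and all $n\ge1$,
\[
I(C_k,n)\le\frac{n^k-n}{k^k-k}
\qquad\text{and}\qquad
I(P_{k-1},n)\le\frac{n^{k-1}-n}{k^{k-2}-1}.
\]
If $n$ is a power of $k$, then both bounds are attained, and in each case the iterated blow-up of $C_k$ is the only extremal graph. In particular,
\[
i(C_k)=\frac{k!}{k^k-k}
\qquad\text{and}\qquad
i(P_{k-1})=\frac{(k-1)!}{k^{k-2}-1}.
\]
\end{theorem}

\begin{theorem}\label{t:exact}
Let $k\ge k_0$, $n\ge k^2$ and $H\in\{C_k,P_{k-1}\}$.
\begin{enumerate}
\item[(a)] The extremal $n$-vertex graphs for $H$ are exactly the balanced blow-ups of $C_k$ in which every part induces an extremal graph.
\item[(b)] Among triangle-free $n$-vertex graphs, $I(H,G)$ is maximized exactly by the balanced blow-ups of $C_k$ with independent parts.
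\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:more}
Let $k\ge k_0$.
\begin{enumerate}
\item[(a)] Every triangle-free $n$-vertex graph has at most $(n/k)^k$ induced $k$-cycles. Moreover, $i_3(C_k)=k!/k^k$ and $i_3(P_{k-1})=(k-1)!/k^{k-2}$.
\item[(b)] Among oriented graphs, every orientation of $C_k$ has inducibility $k!/(k^k-k)$, and $\vec P_{k-1}$ has inducibility $(k-1)!/(k^{k-2}-1)$.
\item[(c)] Among oriented graphs with no transitive triangle, $\vec P_{k-1}$ has inducibility $(k-1)!/k^{k-2}$.
\end{enumerate}
\end{corollary}

Thus the conjectures of Pippenger--Golumbic and Grzesik--Kielak, and both inducibility formulas conjectured in \cite{CLP}, hold for all but finitely many lengths. We do not compute $k_0$, and we do not settle the lengths below it. Nor do we determine $I(H,n)$ exactly for $k<n<k^2$.

\subsection{Method}

Iterated blow-ups are known to be optimal for random graphs \cite{FHL}, random abelian Cayley graphs \cite{FSW} and large Paley graphs of prime order \cite{KW}; see also \cite{Y19}. Those proofs use the fact that any two vertices of $H$ are distinguished by many others. In a cycle they are distinguished by at most four.

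We start instead from the greedy count of Pippenger and Golumbic, which builds an induced path one vertex at a time from disjoint candidate sets. The new ingredient is Theorem~\ref{t:stab}. It says that if the greedy bound is tight up to a factor $e^{\Lambda}$, then the host is within $O(\Lambda)$ of a blow-up of a path, apart from an effect at the last vertex. The distance is measured on the scale of a single pair of parts, and the constant does not depend on the length.

We apply this theorem twice. The first application has $\Lambda=O(1)$ and finds one place where the host looks almost exactly like a blow-up. We cut the host at that place. The second application then has $\Lambda=o(1)$ and gives the global structure. We finish by cleaning vertices and pairs, as is usual in stability proofs such as \cite{BHLP}. The proofs are self-contained and use no computation.

\section{Weights and the greedy bound}

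A \emph{weighted graph} is a finite simple graph $G$ on a vertex set $V$ with weights $\mu:V\to(0,\infty)$. For $A\subseteq V$, we write $|A|=\sum_{v\in A}\mu(v)$ for its \emph{mass} and $\#A$ for its cardinality. The \emph{weight} of a set or sequence of vertices is the \emph{product} of their weights. The \emph{mass} $\|\F\|$ of a family of sets or sequences is the sum of the weights of its members. We write $N(v)$ for the open neighbourhood of $v$, and call $|N(v)|$ its \emph{degree}. Logarithms are natural.

The following is a form of the counting argument in \cite{PG}.

\begin{lemma}\label{l:greedy}
Let $\F$ be a family of sequences of $m$ vertices, and let $W\subseteq V$. Suppose that a set $B(P)\subseteq W$ is assigned to every proper initial segment $P$ of a member of $\F$. Suppose also that for every $(x_1,\dots,x_m)\in\F$ we have $x_i\in B(x_1,\dots,x_{i-1})$ for all $i$, and that these $m$ sets are pairwise disjoint. Then $\|\F\|\le e^{|W|-m}$.
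\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Let $b=|B(\emptyset)|$. After fixing $x_1$, apply the induction hypothesis in $W\setminus B(\emptyset)$. This gives $\|\F\|\le b\,e^{|W|-b-(m-1)}$, and $b\le e^{b-1}$.
\end{proof}

\section{Stability of the greedy bound}

Let $m\ge3$, and let $V=B_1\cup\dots\cup B_{m+1}$ be an ordered partition, with empty parts allowed. A \emph{jump} is an edge between $B_i$ and $B_j$ with $j\ge i+2$. A \emph{gap} is a non-adjacent pair between $B_i$ and $B_{i+1}$ with $i<m$. The \emph{defect} of the partition is
\[
\sum_{i=1}^m(|B_i|-1)^2+|B_{m+1}|+\|\text{jumps}\|+\|\text{gaps}\|.
\]

\begin{theorem}\label{t:stab}
Let $\Delta\ge1$. Let $G$ be a weighted graph with all degrees at most $\Delta$, and let $L\subseteq V$ satisfy $|L|\le\Delta$. Let $\F$ be a nonempty family of induced paths $(x_1,\dots,x_m)$, each meeting $L$ exactly in $x_1$. Put
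\[
\Lambda=|V|-m-\log\|\F\|.
\]
\begin{enumerate}
\item[(a)] Choose $X\in\F$ with probability proportional to its weight. The complement of $L\cup N(X_1)\cup\dots\cup N(X_{m-1})$ has expected mass at most $\Lambda$.
\item[(b)] There is a partition with $B_1=L$ and defect $O(\Lambda+1)$.
\item[(c)] Suppose that every path in $\F$ meets a set $R$ exactly in $x_m$. Then there is a partition with $B_1=L$, defect $O(\Lambda)$ and $|B_m\triangle R|=O(\Lambda)$.
\end{enumerate}
The implied constants depend only on $\Delta$.
\end{theorem}

The proof occupies this section. All implied constants in it depend only on $\Delta$.

\subsection{A random partition}

A \emph{node} is an induced path $P=(x_1,\dots,x_i)$, with $0\le i\le m$, that is empty or meets $L$ exactly in $x_1$. We call $i$ its \emph{order}. Define
\[
U(P)=V\setminus\bigl(L\cup N(x_1)\cup\dots\cup N(x_i)\bigr),\qquad
B(\emptyset)=L,\qquad B(Px)=N(x)\cap U(P).
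\]
If $P$ has order less than $m$, then $Px$ is a node exactly when $x\in B(P)$. We always have $|B(P)|\le\Delta$, and $U(P)$ is the disjoint union of $B(Px)$ and $U(Px)$.

Let $X$ be the random path in (a), and write $X_{<i}=(X_1,\dots,X_{i-1})$. Its \emph{levels} are
\[
B_i=B(X_{<i})\quad(1\le i\le m),\qquad B_{m+1}=U(X_{<m}).
\]
They partition $V$. Write $\ell(v)=i$ if $v\in B_i$, and use notation such as $B_{>i}$ for unions of levels. Then $U(X_{<i})=B_{>i}$ for $i\le m$. We shall bound the expected defect of this partition.

\subsection{Changing the measure}

Let $\pi_0(P)$ be the probability that $X$ begins with $P$. On nodes of order at least one and at least two, respectively, define
\[
\pi_1(Px)=\pi_0(P)\mu(x),\qquad \pi_2(Pxy)=\pi_0(P)\mu(x)\mu(y).
\]
For a function $F$ on nodes, put $\pi_a(F)=\sum_Q\pi_a(Q)F(Q)$, summed over all nodes of order at least $a$.

Summing over nonempty nodes, with the usual conventions for zero terms, we have
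\[
\sum_Q\pi_0(Q)\log\frac{\pi_0(Q)}{\pi_1(Q)}
=\E\log\frac{\pi_0(X)}{\prod_i\mu(X_i)}=-\log\|\F\|.
\]
Also $\sum_Q\pi_0(Q)=m$ and $\sum_Q\pi_1(Q)=|V|-\E|B_{m+1}|$. The inequality $a\log(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$ now gives
\begin{equation}\label{e:entropy}
\E|B_{m+1}|+\sum_Q\Bigl(\sqrt{\pi_0(Q)}-\sqrt{\pi_1(Q)}\Bigr)^2\le\Lambda.
\end{equation}
This proves (a).

Summing first over the last vertex of a node, we deduce from \eqref{e:entropy} that
\[
\sum_Q\Bigl(\sqrt{\pi_1(Q)}-\sqrt{\pi_2(Q)}\Bigr)^2\le\Delta\Lambda,
\]
where $Q$ ranges over nodes of order at least two. Let $a,b\in\{0,1,2\}$, and suppose that $0\le F\le O(1)$ and that $F$ vanishes on nodes of order less than $\max(a,b)$. The triangle inequality in $\ell^2$ gives
\begin{equation}\label{e:transfer}
\sqrt{\pi_a(F)}=\sqrt{\pi_b(F)}+O(\sqrt\Lambda).
\end{equation}
Below, functions are zero on nodes for which they are not explicitly defined.

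\paragraph{Sizes of levels.}
For $P$ of order less than $m$, let $\Phi(P)=(|B(P)|-1)^2$. The vectors $(\sqrt{\pi_0(Px)})_x$ and $(\sqrt{\pi_1(Px)})_x$ have norms $\sqrt{\pi_0(P)}$ and $\sqrt{\pi_0(P)|B(P)|}$. Hence \eqref{e:entropy} gives $\sum_P\pi_0(P)(\sqrt{|B(P)|}-1)^2\le\Lambda$, summed over these nodes. Using $|B(P)|\le\Delta$ and then \eqref{e:transfer}, we obtain
\begin{equation}\label{e:sizes}
\E\sum_{i=1}^m(|B_i|-1)^2=\pi_0(\Phi)=O(\Lambda),
\qquad \pi_1(\Phi)+\pi_2(\Phi)=O(\Lambda).
\end{equation}

\paragraph{Gaps.}
Let $\gamma$ be the expected mass of the jumps. For $w\in B_i$ with $i<m$, put $D(w)=N(w)\cap B_{>i+1}$. The jumps are the pairs $(w,u)$ with $u\in D(w)$. Writing $P=X_{<i}$, we have
\begin{equation}\label{e:D}
D(w)=B(Pw)\setminus B(PX_i),\qquad
B_{i+1}\setminus N(w)=B(PX_i)\setminus B(Pw).
\end{equation}
On nodes of order less than $m$, define
\[
F(Px)=\sum_{w\in B(P)}\mu(w)|B(Pw)\setminus B(Px)|,\qquad
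F'(Px)=\sum_{w\in B(P)}\mu(w)|B(Px)\setminus B(Pw)|.
\]
Then $\pi_0(F)=\gamma$, and $\pi_0(F')$ is the expected mass of the gaps. Exchanging $x$ and $w$ shows that $\pi_1(F)=\pi_1(F')$. By \eqref{e:transfer},
\begin{equation}\label{e:gaps}
\E\|\text{gaps}\|=O(\gamma+\Lambda).
\end{equation}

\paragraph{The last levels.}
Let $\theta$ be the expected mass of the jumps $(w,u)$ with $\ell(u)\ge m$. We always have $\theta\le\Delta(\Delta+\Lambda)$.

Assume now the hypothesis of (c). A node has $\pi_0$-measure zero if it has order less than $m$ and ends in $R$, or has order $m$ and ends outside $R$. By \eqref{e:transfer}, these nodes have total $\pi_1$-measure and total $\pi_2$-measure $O(\Lambda)$. The first bound says that $\E(|R\cap B_{<m}|+|B_m\setminus R|)=O(\Lambda)$. The second shows that jumps $(w,u)$ with $u\in B_m\cap R$ have expected mass $O(\Lambda)$, since for such a jump $X_{<\ell(w)}wu$ is a node of order less than $m$. Together with (a) and the degree bound, this gives
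\begin{equation}\label{e:end}
\E|B_m\triangle R|=O(\Lambda),\qquad \theta=O(\Lambda)
\qquad\text{in case (c).}
\end{equation}

By (a) and \eqref{e:sizes}--\eqref{e:end}, parts (b) and (c) follow by averaging from the next lemma.

\subsection{Bounding the jumps}

\begin{lemma}\label{l:jumps}
$\gamma=O(\Lambda+\theta)$.
\end{lemma}

The idea is that the upper end $u$ of a jump can be added to a path at two different times. Both choices must leave about one unit of candidates for the next vertex. Counting the neighbours of $u$ in the two ways forces a rigid local structure, which turns out to be impossible.

\begin{proof}
Otherwise there is a sequence of instances, with the same $\Delta$, in which $\gamma>0$ and $\Lambda+\theta=o(\gamma)$. In this proof $o(\cdot)$ refers to that sequence. By \eqref{e:transfer}, for bounded nonnegative $F$ as there,
\begin{equation}\label{e:transfer2}
\pi_a(F)=O(\gamma)\quad\Longrightarrow\quad\pi_b(F)=\pi_a(F)+o(\gamma).
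\end{equation}

Choose a triple $(X,w,u)$, where $(w,u)$ is a jump for the levels of $X$, with probability $\pi_0(X)\mu(w)\mu(u)/\gamma$. Write $\av{\cdot}$ for expectation under this distribution, and $Y\approx Y'$ if $\av{|Y-Y'|}=o(1)$. The symbol $\E$ still refers to the original distribution of $X$. Put
\[
i=\ell(w),\qquad j=\ell(u),\qquad P=X_{<i}.
\]
Then $Pw$ and $Pwu$ are nodes, and $j<m$ with probability $1-o(1)$. Define
\begin{align*}
p&=|\{y\in N(u):i<\ell(y)<j\}|, & s&=|N(u)\cap B_j|,\\
q&=|\{y\in N(u):i<\ell(y)<j-1\}|, & f&=|N(u)\cap B_{>j}|,\\
t&=|B(Pw)\setminus N(u)|.
\end{align*}
All five quantities lie in $[0,\Delta]$.

\step{Step 1: We have}
\begin{equation}\label{e:unit}
|B_{i+1}|\approx1,\qquad |B(Pw)|\approx1,\qquad |B(Pwu)|\approx1,\qquad f\approx1.
\end{equation}
On the event $j<m$, these four quantities equal $|B(Q)|$ for $Q=PX_i$, $Pw$, $Pwu$ and $X_{<j}u$, respectively. Each of these nodes has order less than $m$. Their distributions are bounded pointwise by $\Delta^2\pi_0/\gamma$, $\Delta\pi_1/\gamma$, $\pi_2/\gamma$ and $\Delta\pi_1/\gamma$, respectively. So \eqref{e:unit} follows from \eqref{e:sizes}.

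\step{Step 2: We have $\av p\ge1-o(1)$.}
For a node $Qy$ of order less than $m$, let $F(Qy)$ be the mass of the edges between $V\setminus(B(Q)\cup U(Q))$ and $B(Qy)$. Thus $F\le\Delta^2$. The value $F(X_{<r}X_r)$ is the mass of the edges between $B_{<r}$ and $B_{r+1}$. So $\pi_0(F)$ counts once each jump whose upper end has level at most $m$, and $\pi_0(F)=(1-o(1))\gamma$.

On the other hand, $\pi_1(F)$ is the expected mass of the triples $(w,y,u)$ with $w,y\in N(u)$, $\ell(w)<\ell(y)<\ell(u)$ and $\ell(y)<m$. Hence $\pi_1(F)\le\gamma\av p$. Now apply \eqref{e:transfer2}.

\step{Step 3: We have $p\approx1$ and $s\approx t\approx q\approx0$.}
Since $B_{>i}=U(P)$ is the disjoint union of $B(Pw)$ and $U(Pw)$,
\[
p+s+f=|N(u)\cap U(P)|=|B(Pw)|-t+|B(Pwu)|.
\]
By \eqref{e:unit}, $p+s+t\approx1$. Since $s,t\ge0$, Step 2 gives $s\approx t\approx0$, and then $p\approx1$.

To bound $q$, fix $X$ and $u$. Let $J$ be the set of $w$ for which $(w,u)$ is a jump, and regard $p$ and $q$ as functions on $J$. If $w,y\in J$ and $\ell(w)<\ell(y)$, then
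\[
p(w)-p(y)=|\{z\in J:\ell(w)<\ell(z)\le\ell(y)\}|.
\]
The set of such $y$ has mass $q(w)$. Of the two orderings of any pair $y,z$ in it, at least one has $\ell(z)\le\ell(y)$. Therefore
\[
\tfrac12q(w)^2\le\sum_{y\in J}\mu(y)\bigl(|p(w)-1|+|p(y)-1|\bigr).
\]
Sum over $w\in J$ with weights $\mu(w)$, use $|J|\le\Delta$, and average over $X$ and $u$. This gives $\av{q^2}\le4\Delta\av{|p-1|}=o(1)$.

\step{Step 4: We have $|D(w)|\approx0$.}
Fix $X$ and $w$. Consider the ordered pairs $(u,u')\in D(w)^2$, with $u=u'$ allowed, for which $\ell(u)-\ell(u')$ is even and nonnegative. Their mass is at least $|D(w)|^2/4$. If $u'$ is not adjacent to $u$, then it is counted by $t$. If it is adjacent, then it is counted by $s$ or by $q$. Hence $\av{|D(w)|}\le4\av{t+s+q}=o(1)$. Equivalently,
\begin{equation}\label{e:second}
\E\sum_{w\in B_{<m}}\mu(w)|D(w)|^2=o(\gamma).
\end{equation}

\step{Step 5: With probability $1-o(1)$,}
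\begin{equation}\label{e:switch}
j<m,\qquad X_{i+1}\in N(w),\qquad |B(Pwu)\setminus N(X_{i+1})|\ge\tfrac12.
\end{equation}
By \eqref{e:D}, \eqref{e:unit} and Step 4,
\[
|B_{i+1}\setminus N(w)|=|B_{i+1}|-|B(Pw)|+|D(w)|\approx0.
\]
Define
\[
F(Qxy)=\sum_{z\in B(Q)\setminus N(y)}\mu(z)\,|B(Qz)\setminus B(Qx)|.
\]
Then $\pi_1(F)=\gamma\av{|B_{i+1}\setminus N(w)|}=o(\gamma)$, while $\pi_0(F)/\gamma$ is the probability that $X_{i+1}\notin N(w)$. By \eqref{e:transfer2}, this probability is $o(1)$.

Next, suppose that $j<m$. A vertex of $B_{>j}\setminus D(w)$ lies in $U(P)$ and is adjacent to neither $w$ nor $X_{i+1}$. Thus
\[
|B(Pwu)\setminus N(X_{i+1})|\ge f-|D(w)|\approx1.
\]
This proves \eqref{e:switch}.

\step{Step 6: The contradiction.}
If we replace $X_i$ by $w$, then \eqref{e:switch} makes $u$ the lower end of many jumps, which \eqref{e:second} forbids. To make this precise, define on nodes of order less than $m$
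\begin{align*}
K(Qzy)&=\bigl|\{v\in B(Qz):|B(Qzv)\setminus N(y)|\ge\tfrac12\}\bigr|,\\
F(Qxy)&=\sum_{z\in B(Q)\cap N(y)}\mu(z)K(Qzy).
\end{align*}
Both functions are bounded. By \eqref{e:switch}, $\pi_0(F)\ge(1-o(1))\gamma$.

However, $\pi_0(K)$ is at most the expected mass of the vertices $v\in B_{<m}$ with $|D(v)|\ge1/2$. This is $o(\gamma)$ by \eqref{e:second}, so $\pi_2(K)=o(\gamma)$ by \eqref{e:transfer2}. Summing first over $x$ gives $\pi_2(F)\le\Delta\pi_2(K)=o(\gamma)$. One more application of \eqref{e:transfer2} yields $\pi_0(F)=o(\gamma)$, a contradiction.
\end{proof}

This completes the proof of Theorem~\ref{t:stab}.

\section{Graphs in which every vertex lies in many copies}

From now on, asymptotic notation refers to a sequence of graphs with $k\to\infty$ and $n\ge k^2$. Implied constants are absolute, and all estimates are uniform over vertices and pairs. We treat two cases together:
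\[
H=C_k,\ \ h=k,\ \ \kappa=1;
\qquad\text{or}\qquad
H=P_{k-1},\ \ h=k-1,\ \ \kappa=k.
\]
Give every vertex of the $n$-vertex graph $G$ weight $k/n$, so that $|V|=k$. A \emph{copy} is a vertex set inducing $H$. If all copies in a family contain a set $S$, the \emph{$S$-mass} of the family is the sum of the weights of the sets $Q\setminus S$ over its members $Q$. Let $c(S)$ be the $S$-mass of all copies containing $S$. We omit braces for singletons.

Given a partition $(V_j)_{j\in\mathbb Z_k}$, let $G^*$ be the blow-up of $C_k$ with these parts that agrees with $G$ inside each part. A pair is \emph{wrong} if $G$ and $G^*$ differ on it. For a set $Z$ of pairs, put $d_Z(v)=|\{u:uv\in Z\}|$.

\begin{proposition}\label{p:structure}
Suppose that $c(v)\ge(1-o(1))\kappa$ for every vertex $v$. Then there is a partition $(V_j)_{j\in\mathbb Z_k}$, with set of wrong pairs $Z$, such that
\begin{enumerate}
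\item[(i)] $\sum_j(|V_j|-1)^2+\|Z\|=o(1)$;
\item[(ii)] $\max_v d_Z(v)=o(1)$;
\item[(iii)] if $k$ is large and $Z\ne\emptyset$, then $I(H,G^*)>I(H,G)$.
\end{enumerate}
\end{proposition}

\subsection{Counting tools}

The \emph{position} of a vertex in a path is its distance from the nearer end. In a cycle, all vertices have the same position. In either case there are at most $\kappa$ positions. The next lemma does not use the hypothesis of Proposition~\ref{p:structure}.

\begin{lemma}\label{l:root}
Let $v\in S$ with $\#S\le4$, let $A\subseteq V$ with $|A|\le2$, and let $r\ge0$. The copies that contain $S$, have $v$ in a prescribed position, and have at least $r$ vertices in $A$ have $S$-mass $O(2^{-r})$. In particular, $c(S)=O(\kappa)$. Moreover, if $v$ has degree $d$, then $c(v)=O(\kappa(d+d^2)e^{-d})$.
\end{lemma}

\begin{proof}
First allow arbitrary vertex weights, and count copies with $v$ in a prescribed position. Choose the $a\in\{1,2\}$ neighbours of $v$ in the copy. These choices have mass at most $d^a$.

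List the vertices of the copy other than $v$ as $z_1,\dots,z_{h-1}$. For a cycle, go around it. For a path, go away from $v$ along one arm and then along the other. If $z_{j+1}$ is not a neighbour of $v$, it lies in
\[
N(z_j)\setminus\bigl(N(v)\cup N(z_1)\cup\dots\cup N(z_{j-1})\bigr).
\]
These sets are disjoint subsets of $V\setminus N(v)$. By Lemma~\ref{l:greedy}, the $v$-mass of the copies is at most
\[
d^ae^{|V|-d-(h-1-a)}\le(d+d^2)e^{-d}e^{|V|-k+4}.
\]
With the original weights, this proves the last assertion.

Now double the weights in $A$, and then give each vertex of $S$ weight $1$. The total mass is at most $k+6$, so the displayed bound is $O(1)$. The new weight of $Q\setminus\{v\}$ is at least $2^{r-4}$ times the old weight of $Q\setminus S$ for every copy $Q$ under consideration. This proves the first assertion.
\end{proof}

We record two consequences for sets $S$ with $1\le\#S\le2$.

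\begin{enumerate}
\item[(R1)] For any set $Z$ of pairs, the copies containing $S$ and a pair of $Z$ other than $S$ have $S$-mass
\[
O(\kappa)\Bigl(\|Z\|+\sum_{v\in S}d_Z(v)\Bigr).
\]
The factor $\kappa$ can be omitted if the position of a vertex of $S$ is prescribed. To see this, apply the lemma to $S\cup e$ and sum over $e\in Z$.

\item[(R2)] Fix a partition into $k$ parts of mass at most $2$. Call a copy containing $S$ \emph{degenerate} if it has at least $\sqrt k$ vertices in one part, or if it is a path with a vertex of $S$ within distance $\sqrt k$ of an end. Degenerate copies have $S$-mass $o(\kappa)$. Indeed, the first kind contributes $O(k\kappa2^{-\sqrt k})$. The second contributes $O(\sqrt k)$ and occurs only when $\kappa=k$.
\end{enumerate}

A \emph{module} is a vertex set to which every outside vertex is either completely joined or not joined at all. Paths with at least four vertices and cycles with at least five have no proper module with more than one vertex. So an induced path or cycle of this length either lies inside a given module of the host or meets it at most once. This has the following consequence.

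\begin{enumerate}
\item[(R3)] In a blow-up of $C_k$, an induced path with at least four vertices that is not inside a part has one vertex in each part of an arc of $\mathbb Z_k$, in order. Two disjoint such paths with no edges between them occupy disjoint arcs separated on both sides. In particular, they have at most $k-2$ vertices in total.
\end{enumerate}

We now prove Proposition~\ref{p:structure}. Its hypothesis and Lemma~\ref{l:root} show that all degrees in $G$ are $O(1)$. Also, the copies have total mass
\begin{equation}\label{e:total}
\frac1h\sum_v\mu(v)c(v)\ge(1-o(1))\kappa.
\end{equation}

\subsection{Finding a place to cut}

There is a vertex $v_0$ for which the family
\[
\F=\{(x_1,\dots,x_{k-2}):v_0x_1\dots x_{k-2}\text{ is an induced path}\}
\]
has mass bounded below by a positive constant. In the cycle case, any $v_0$ gives $\|\F\|\ge c(v_0)/|N(v_0)|$. In the path case, use \eqref{e:total} and average over endpoints.

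Apply Theorem~\ref{t:stab}(b) with $L=N(v_0)$, $m=k-2$ and $\Lambda=O(1)$. We obtain a partition $A_1,\dots,A_{k-1}$ of defect $O(1)$. In particular, every part has mass $O(1)$.

For $6\le i\le k-7$, call $A_{i-4},\dots,A_{i+4}$ the \emph{window} at $i$. Let $Z_i$ be the set of jumps and gaps that meet this window. Call $v\in A_i$ \emph{good} if $i$ is in this range and
\[
\|Z_i\|+\sum_{j=i-4}^{i+4}(|A_j|-1)^2\le k^{-1/2},
\qquad d_{Z_i}(v)\le k^{-1/2}.
\]
By Markov's inequality, the vertices that are not good have mass $O(\sqrt k)$.

In the cycle case, fix any good vertex $v$ and consider the copies through it. They have $v$-mass at least $1-o(1)$.

In the path case, the $v$-mass of the copies ending at $v$ is $O(1)$ for every $v$, by Lemma~\ref{l:root}. Its average over $v$ is at least $2-o(1)$, by \eqref{e:total}. So we can fix a good $v$ for which it is at least $2-o(1)$. In this case we consider only the copies ending at $v$.

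Let $v\in A_i$. Form $G'$ from $G$ by reversing the adjacency of every pair in $Z_i$. Degrees in $G'$ are still $O(1)$. In $G'$, each part $A_j$ in the window is completely joined to $A_{j-1}\cup A_{j+1}$ and has no other outside neighbours. In particular, it is a module.

Discard the copies that contain a pair of $Z_i$ or lie inside $A_i$. By (R1) and Lemma~\ref{l:root}, this loses $v$-mass $o(1)$. Each remaining copy is also a copy in $G'$, and meets every part in the window at most once.

\subsection{Proof of (i)}

\paragraph{Cycles.}
Delete $v$ from the remaining copies. This gives a family of induced paths of order $m=k-1$ in $G'-A_i$, of mass at least $1-o(1)$. Each can be ordered so that it meets $L=A_{i+1}$ exactly in its first vertex and $R=A_{i-1}$ exactly in its last. The host has mass $k-1+o(1)$. Thus Theorem~\ref{t:stab}(c) applies with $\Lambda=o(1)$.

\paragraph{Paths.}
The neighbour of $v$ in a remaining copy lies in $A_{i-1}$ or $A_{i+1}$. The window is symmetric, so we may assume that copies of $v$-mass at least $1-o(1)$ use $A_{i+1}$. These copies avoid $A_{i-1}$. Deleting $v$ gives a family of induced paths of order $m=k-2$ in $G'-(A_{i-1}\cup A_i)$, each meeting $L=A_{i+1}$ exactly in its first vertex. Again $\Lambda=o(1)$.

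Put $R=A_{i-2}$. A vertex of one of these copies that lies in $R$ has at most one neighbour in the copy, namely in $A_{i-3}$. So it is the last vertex. If the copy avoids $R$, the same reasoning shows that only its last vertex can lie in $A_{i-3}$. In that case $R$ is disjoint from $L\cup N(x_1)\cup\dots\cup N(x_{m-1})$. By Theorem~\ref{t:stab}(a), the paths avoiding $R$ form a proportion at most $\Lambda/|R|=o(1)$ of the family. After discarding them, Theorem~\ref{t:stab}(c) applies with $\Lambda=o(1)$.

\medskip
In both cases we get a partition $B_1=L,B_2,\dots,B_{m+1}$ with defect $o(1)$ and $|B_m\triangle R|=o(1)$. Arrange $k$ parts cyclically as
\[
B_1,\dots,B_{k-1},A_i\quad\text{(cycles)},\qquad
B_1,\dots,B_{k-2},A_{i-1},A_i\quad\text{(paths)},
\]
and add $B_{m+1}$ to any part. Every wrong pair of $G$ belongs to $Z_i$, is counted in the new defect, or meets $B_{m+1}\cup(B_m\triangle R)$. The pairs of the last kind have mass $o(1)$, because degrees and part masses are bounded. This proves (i).

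Since $\sum_j|V_j|=k$, property (i) implies
\begin{equation}\label{e:product}
|V_j|=1+o(1)\ \text{ uniformly in }j,\qquad \prod_j|V_j|=1-o(1).
\end{equation}

\subsection{Proof of (ii)}

Fix any vertex $v$. Choose $z_j\in V_j$ uniformly and independently, and let $T=\{j:z_j\in N(v)\}$. Define
\[
\cE_j=\bigl\{\{j-1,j+1\},\ \{j-1,j,j+1\}\bigr\},\qquad \cE=\bigcup_j\cE_j.
\]
The families $\cE_j$ are disjoint. We first show that
\begin{equation}\label{e:type}
\Pr(T\in\cE)=1-o(1).
\end{equation}

Discard the copies through $v$ that are degenerate or contain a wrong pair avoiding $v$. Apply (R2), and apply (R1) to the wrong pairs avoiding $v$. The remaining copies $Q$ have $v$-mass at least $(1-o(1))\kappa$. By (R3), each component of $G[Q]-v$ occupies an arc.

In the cycle case, $Q\setminus\{v\}$ misses exactly one part $V_j$, and the neighbours of $v$ in $Q$ lie in $V_{j-1}$ and $V_{j+1}$. By \eqref{e:product}, these copies have $v$-mass at most $(1+o(1))\Pr(T\in\cE_j)$. Summing over $j$ proves \eqref{e:type}.

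In the path case, $Q\setminus\{v\}$ misses exactly two parts. Call $\{j,j'\}$ \emph{compatible} with $T$ if its removal from $\mathbb Z_k$ leaves two arcs, each with at least $\sqrt k$ elements, and $T\setminus\{j,j'\}$ consists of one end of each arc. By \eqref{e:product}, the $v$-mass of the remaining copies is at most $1+o(1)$ times the expected number of compatible pairs.

If there is a compatible pair, then $\#T\le4$. So only $O(1)$ compatible pairs have both elements within distance one of $T$. If $j'$ is not within distance one of $T$, compatibility forces $T\in\cE_j$. This determines $j$ and leaves at most $k$ choices for $j'$. Hence
\[
(1-o(1))k\le k\Pr(T\in\cE)+O(1),
\]
which again proves \eqref{e:type}.

Next we show that a single $\cE_j$ carries almost all the probability. Let $T'$ be an independent copy of $T$. Form $T''$ by copying each coordinate from $T$ or $T'$ according to independent fair coins. Since the coordinates of $T$ are independent, $T''$ has the same distribution as $T$.

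Members of different families $\cE_j,\cE_{j'}$ have Hamming distance between $2$ and $6$. So a shortest path in the cube from one to the other must leave $\cE$. If $T$ and $T'$ lie in different families, it follows that $T''\notin\cE$ with conditional probability at least $2^{-6}$. By \eqref{e:type}, we get $\sum_j\Pr(T\in\cE_j)^2=1-o(1)$. Thus there is $j=j(v)$ with
\[
\Pr(T\in\cE_j)=1-o(1).
\]

This probability equals $\prod_{l\ne j}(1-a_l)$. Here $a_l$ is the proportion of $V_l$ outside $N(v)$ if $l=j\pm1$, and the proportion inside $N(v)$ otherwise. Hence $\sum_{l\ne j}a_l=o(1)$. In other words, if $v$ were placed in $V_{j(v)}$, it would have $d_Z(v)=o(1)$.

Suppose $v$ currently lies in $V_l$ with $l\ne j(v)$. One of $l-1,l+1$ lies outside $\{j(v)-1,j(v),j(v)+1\}$, so currently $d_Z(v)\ge1-o(1)$. By (i), such vertices have total mass $o(1)$. Now move every vertex $v$ to $V_{j(v)}$ simultaneously. Since only mass $o(1)$ moves, the new partition satisfies both (i) and (ii). We use this partition from now on.

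\subsection{Proof of (iii)}

Let $S=\{x,y\}$ be a wrong pair. We claim that $c(S)=o(\kappa)$. By (i), (ii), (R1) and (R2), it suffices to show that no nondegenerate copy $Q$ has $S$ as its only wrong pair. Suppose that $Q$ is such a copy.

If $H$ is a cycle, then $Q\setminus\{x\}$ and $Q\setminus\{y\}$ induce paths in $G^*$. By (R3), each meets every part at most once. Since $x$ and $y$ lie in different parts, $Q$ has one vertex in each part. Then $G^*[Q]$ has $k$ edges and $G[Q]$ has $k\pm1$, a contradiction.

If $H$ is a path and $xy$ is an edge of $G$, then $G^*[Q]$ consists of two paths, each with more than $\sqrt k$ vertices. They have $k-1$ vertices in total, contradicting (R3).

If $H$ is a path and $xy$ is not an edge of $G$, write the path as $Q_1xQ_2yQ_3$, with $Q_2$ nonempty. Then $Q_1xyQ_3$ is an induced path of $G^*$, so it occupies an arc. Say $x\in V_j$ and $y\in V_{j+1}$. The first vertex of $Q_2$ is adjacent to $x$, so it lies in $V_{j-1}$, $V_j$ or $V_{j+1}$. It is therefore adjacent to the vertex of $Q_1\cup Q_3$ in $V_{j-2}$, $V_{j-1}$ or $V_{j+2}$, respectively. This is impossible in an induced path, and the claim follows.

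On the other hand, by \eqref{e:product}, the copies in $G^*$ that contain $S$ have $S$-mass at least $(1-o(1))\kappa$. By (R1) applied to $G^*$, those containing another wrong pair have $S$-mass $o(\kappa)$. A set with no wrong pair is a copy in both graphs or in neither. Therefore
\[
I(H,G^*)-I(H,G)\ge(1-o(1))\,\kappa\,(n/k)^{h-2}\,\#Z.
\]
This proves (iii) and completes the proof of Proposition~\ref{p:structure}.\qed

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{t:exact}]
It suffices to consider an arbitrary sequence of maximizers $G$, with $k\to\infty$ and $n\ge k^2$, and show that they eventually have the stated form.

In a balanced blow-up with independent parts, each part has mass $1+O(1/k)$, so \eqref{e:product} holds. Hence $I(H,G)\ge(1-o(1))\kappa(n/k)^h$ in both (a) and (b).

We use Zykov symmetrization \cite{Zykov}. Let $M(u)$ and $M(u,v)$ be the numbers of copies containing the indicated vertices. Deleting $u$ and adding a non-adjacent twin of $v$ preserves triangle-freeness. Maximality therefore gives $M(u)\ge M(v)-M(u,v)$. Summing over $v\ne u$, we obtain
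\begin{equation}\label{e:zykov}
M(u)\ge\frac{h\,I(H,G)}{n+h-1}.
\end{equation}
Thus $c(u)=M(u)(k/n)^{h-1}\ge(1-o(1))\kappa$ for every $u$, and Proposition~\ref{p:structure} applies.

In (a), property (iii) gives $G=G^*$. In (b), property (ii) shows that any two vertices of $V_j$ have a common neighbour in $V_{j+1}$. So the parts are independent, $G^*$ is triangle-free, and again $G=G^*$.

Let $n_j=\#V_j$. Every copy lies inside a part or meets each part at most once. Hence
\begin{equation}\label{e:recursion}
I(H,G)=e_h(n_1,\dots,n_k)+\sum_jI(H,G[V_j]),
\end{equation}
where $e_h$ is the elementary symmetric polynomial of degree $h$. In (b) the sum vanishes. In (a), every $G[V_j]$ must be extremal.

Suppose that two parts have sizes $a\ge b+2$. Replacing these sizes by $a-1$ and $b+1$ increases $e_h$ by $a-b-1$ times $e_{h-2}$ of the other sizes. By \eqref{e:product}, the increase is at least
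\[
(1-o(1))(a-b-1)(n/k)^{h-2}.
\]
This is already a contradiction in (b).

In (a), we put extremal graphs in the two new parts and bound the decrease of the sum in \eqref{e:recursion}. Write $g(r)=I(H,r)$. There is no decrease if $a<h$, so assume $a\ge h$ and put $\rho=g(a)/\binom ah\le1$. Deleting a vertex in the fewest copies gives $g(a)-g(a-1)\le hg(a)/a$. Duplicating a vertex in the most copies gives $g(b+1)-g(b)\ge hg(b)/b$. Averaging over $b$-vertex subsets gives $g(b)\ge\rho\binom bh$. The decrease is therefore at most
\[
\rho\left[\binom{a-1}{h-1}-\binom{b-1}{h-1}\right]
\le(a-b)\frac{a^{h-2}}{(h-2)!}
=o(1)\,(a-b-1)(n/k)^{h-2},
\]
since $a\le2n/k$. This is again a contradiction, so the blow-up is balanced.

Finally, by \eqref{e:recursion}, all the graphs described in (a) have the same number of copies, and so do all those described in (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
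Fix $k\ge k_0$ and let $\alpha=\lim_n I(H,n)/n^h=i(H)/h!$. For $t\ge k$, Theorem~\ref{t:exact} gives
\[
I(H,kt)=\kappa t^h+kI(H,t).
\]
Dividing by $t^h$ and letting $t\to\infty$, we get $\alpha=\kappa/(k^h-k)$.

Now let $G$ be any graph on $n$ vertices. Substitute an extremal $t$-vertex graph for each vertex of $G$. This shows that $I(H,nt)\ge I(H,G)t^h+nI(H,t)$. Letting $t\to\infty$ gives $I(H,G)\le\alpha(n^h-n)$, which is the stated bound in each case.

By \eqref{e:recursion} and induction, the iterated blow-up attains this bound when $n=k^s$. Uniqueness follows from Theorem~\ref{t:exact}(a) by induction on $s$, once it is checked for $n=k$. That case is trivial for cycles. For paths, equality means that deleting any vertex leaves $P_{k-1}$. Counting edges shows that the graph is $2$-regular, and so it is $C_k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:more}]
(a) Replace each vertex of a triangle-free graph $G$ by $t=k^2$ independent twins. Theorem~\ref{t:exact}(b) gives $I(H,G)t^h\le\kappa(nt/k)^h$. Thus $I(H,G)\le\kappa(n/k)^h$, and this is attained whenever $k$ divides $n$.

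(b) Forgetting the directions gives the upper bounds, by Theorem~\ref{t:main}. They are attained by the iterated blow-ups of the given orientation of $C_k$ and of the directed cycle $\vec C_k$, respectively.

(c) Balanced blow-ups of $\vec C_k$ with independent parts give the lower bound. For the upper bound, take a sequence of maximizers with $k\to\infty$ and $n\ge k^2$. The argument for \eqref{e:zykov} shows that the directed copies through each vertex $v$ have $v$-mass at least $(1-o(1))k$. So Proposition~\ref{p:structure} applies to the underlying graph $G$, with $H=P_{k-1}$.

Suppose that $x\to y$ is an edge inside $V_j$. Since there is no transitive triangle, every common neighbour of $x$ and $y$ is an in-neighbour of $x$. By (ii), the out-neighbours of $x$ outside $V_j$ have mass $o(1)$. A directed copy through $x$ must do one of three things: end at $x$, contain one of these out-neighbours, or contain a second vertex of $V_j$. In the last case it contains a wrong pair or lies inside $V_j$. By Lemma~\ref{l:root} and (R1), all these copies together have $x$-mass $o(k)$, a contradiction.

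Thus the parts are independent. By (iii), the number of directed copies is at most
\[
I(P_{k-1},G^*)=e_{k-1}(n_1,\dots,n_k)\le k(n/k)^{k-1},
\]
where the last step is Maclaurin's inequality. This holds for all large $k$ and all $n\ge k^2$, which proves (c).
\end{proof}

\end{document}
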